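\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\vol}{vol}

\title[Positively curved torus actions in dimensions six and seven]{Positively curved manifolds of almost maximal symmetry rank in dimensions six and seven}
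\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed simply connected positively curved manifold of dimension $n=6$ or $7$ with an effective isometric $T^{n-4}$-action, and suppose that $b_3(M)\leq 1$.

For $n=6$ we show that $\chi(M)\leq 6$ and that $M$ is diffeomorphic to one of nine explicit manifolds. This applies to all orientable positively curved GKM manifolds of dimension six. For $n=7$ we show that $M$ is homeomorphic to a sphere, or diffeomorphic to an Eschenburg space or to a circle quotient of $S^5\times S^3$. The main tool is a Chern--Gauss--Bonnet formula for the singular four-dimensional orbit space.
\end{abstract}

\maketitle

\section{Introduction}

Most theorems on positively curved manifolds with torus symmetry conclude that the manifold resembles a compact rank one symmetric space. Goertsches and Wiemeler \cite{GW} proved this at the level of real cohomology for GKM actions in which any three weights at a fixed point are independent. Kennard, Wiemeler and Wilking \cite{KWW} and Nienhaus \cite{Ni} obtained the same conclusion for all torus actions of rank at least seven, respectively six, on even-dimensional manifolds with vanishing odd Betti numbers. See \cite{NW} for recent work in rank three. These hypotheses exclude the Wallach flag manifolds and Eschenburg's biquotient $\SU(3)/\!/T^2$, although all of them carry isometric GKM actions \cite[Appendix A]{GW}. For GKM manifolds in general the classification has been open already in dimension six.

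The same gap appears in the classification by symmetry rank. Closed simply connected positively curved $n$-manifolds with an effective isometric action of a torus of the maximal rank $\lfloor\frac{n+1}{2}\rfloor$ were classified by Grove and Searle \cite{GS}. For rank one less, the homeomorphism types are known if $n=4$ \cite{HK}, $n=5$ \cite{Ro} or $n\geq 8$ \cite{FR,Wi}. What remains are $T^2$-actions in dimension six and $T^3$-actions in dimension seven. Here the examples include the two flag manifolds $\SU(3)/T^2$ and $\SU(3)/\!/T^2$, and infinitely many Aloff--Wallach and Eschenburg spaces \cite{Es82,Es84}. Fang and Rong \cite[Problems 0.1 and 0.2]{FR} posed the problems of showing that $b_2\leq 2$ in dimension six and $b_2\leq 1$ in dimension seven, and of classifying these manifolds. They showed that $b_2=0$ characterizes the spheres. In dimension six the best bound on the Euler characteristic that we know of is $\chi\leq 14$, due to Amann and Kennard \cite{AK}.

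We solve the first of these problems, and reduce the second to an explicit list, under an assumption on the third Betti number. By an Eschenburg space we mean any quotient of $\SU(3)$ by a free two-sided circle action.

\begin{theorem}\label{thm:main}
Let $M$ be a closed simply connected positively curved manifold of dimension $n\in\{6,7\}$ with an effective isometric action of $T^{n-4}$. Assume that $b_3(M)\leq 1$.
\begin{enumerate}
\item If $n=6$, then $\chi(M)\leq 6$, and $M$ is diffeomorphic to one of
\[
S^6,\qquad \C P^3,\qquad \SU(3)/T^2,\qquad \SU(3)/\!/T^2,
\]
or to one of
\begin{gather*}
S^2\times S^4,\qquad \C P^3\#\C P^3,\qquad P(\cO\oplus\cO(3))\to\C P^2,\\
\C P^3\#(S^2\times S^4),\qquad (S^2\times S^4)\#(S^2\times S^4).
\end{gather*}
\item If $n=7$, then $M$ is homeomorphic to $S^7$, or diffeomorphic to an Eschenburg space or to a quotient of $S^5\times S^3$ by a free linear circle action. Its real cohomology ring is that of $S^7$ or of $S^2\times S^5$.
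\end{enumerate}
In particular $b_2(M)\leq 2$ if $n=6$, and $b_2(M)\leq 1$ if $n=7$.
\end{theorem}

The bounds on $\chi$ and $b_2$ are sharp, and both rings in (2) occur. For GKM manifolds the assumption on $b_3$ holds by definition, so Synge's theorem gives the following.

\begin{cor}\label{cor:gkm}
A closed connected orientable six-manifold with a GKM action and an invariant metric of positive sectional curvature has at most six fixed points. It is diffeomorphic to one of the nine manifolds in Theorem~\ref{thm:main}(1).
\end{cor}

The assumption on $b_3$ also holds if $M$ is rationally elliptic, as Bott's conjecture predicts. In dimension six this follows from $\chi(M)>0$ and \cite{Ha}, and in dimension seven from the list in \cite{He}. We are not able to remove it. Nor do we decide whether the last five manifolds in (1), or the quotients of $S^5\times S^3$ in (2), carry such metrics.

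The new ingredient is a Chern--Gauss--Bonnet formula (Theorem~\ref{thm:GB}). In the essential case the orbit space $X=M/T$ is a topological four-manifold whose singular set is a trivalent graph $\Gamma$. If $\Gamma$ has $v$ vertices, then the Euler form of the quotient metric satisfies
\[
\int_{X\setminus\Gamma}\Eu=\chi(X)-\frac v4.
\]
By a lemma of Milnor the left hand side is positive in positive curvature. This takes the place of the angle-sum argument of Hsiang and Kleiner \cite{HK} for three-dimensional orbit spaces.

Section~\ref{sec:trivalent} introduces the relevant class of actions and their graphs, and Section~\ref{sec:strategy} outlines the proof. In Section~\ref{sec:models} we describe the model actions. Section~\ref{sec:curv} contains the geometric part of the argument. In Section~\ref{sec:diffeo} we recover the manifold from its graph and finish the proof.

\section{Torus actions of cohomogeneity four}\label{sec:trivalent}

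Throughout, $M$ is a closed simply connected manifold of dimension $n\geq 6$ with an effective action of a torus $T$ of dimension $r=n-4$. We write $\pi:M\to X=M/T$ for the orbit map, $\Lambda=\pi_1(T)\subset\mft$ for the integral lattice, and $G$ for the group of diagonal matrices in $\SU(3)$.

\begin{definition}\label{def:trivalent}
The action is \emph{trivalent} if at every point with non-trivial isotropy group the slice representation is equivalent to one of the following:
\begin{itemize}
\item[(E)] $S^1$ acting on $\R\oplus\C^2$ by $z\cdot(s,w)=(s,zw)$;
\item[(V)] $G$ acting on $\C^3$.
\end{itemize}
We also require that orbits of type (V) exist, and that the closure of every component of the set of orbits of type (E) contains one.
\end{definition}

Consider a trivalent action. Let $S\subset M$ be the set of points with non-trivial isotropy, and put $\Gamma=\pi(S)$. In the representation (V) these points form the three coordinate axes. The axes are fixed by three different circles, any two of which generate $G$. Hence $\Gamma$ is a trivalent graph whose vertices are the orbits of type (V). We label each edge $e$ by its isotropy circle $C_e\subset T$. The edges at a vertex have different labels, so there are no loops. The number of vertices is denoted by $v$. It is even, because there are $3v/2$ edges.

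If $n=6$, the vertices are the fixed points and $v=\chi(M)$. If moreover $b_3(M)=0$, then $H^{\mathrm{odd}}(M;\R)=0$ and the action is of GKM type, with GKM graph $\Gamma$. In this case $\Gamma$ is connected, as one sees from the description of $H^0_T(M)$ in \cite[Theorem 7.2]{GKM}.

The maps
\[
w\mapsto\frac{(|w_1|^2-|w_2|^2,\,2w_1\bar w_2)}{|w|},\qquad
z\mapsto(|z_1|^2-|z_3|^2,\,|z_2|^2-|z_3|^2,\,z_1z_2z_3)
\]
induce homeomorphisms $\C^2/S^1\to\R^3$ and $\C^3/G\to\R^4$. The second one also shows that $S^5/G$ is homeomorphic to $S^3$. Thus $X$ is a closed topological four-manifold. It is simply connected because $M$ is simply connected and $T$ is connected.

We extend the smooth structure of $X\setminus\Gamma$ to $X$ as follows. Choose an auxiliary invariant metric which near each vertex $p$ is a flat product metric on $T'\times\C^3$, where $T=T'\times T_p$. The normal exponential map of $S$ and the first map above identify a neighborhood of an open edge with a neighborhood of the zero section in a vector bundle of rank three. This defines a smooth structure away from the vertices. Near a vertex it is invariant under scaling in $\C^3$. So $S^5/G$ becomes a smooth manifold, necessarily diffeomorphic to $S^3$, and we identify the cone over it with $\R^4$.

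The next lemma is the place where the third Betti number enters. Compare \cite{AM} for orbit spaces of equivariantly formal actions.

\begin{lemma}\label{lem:b3}
Suppose that the isotropy groups of a trivalent action generate a subtorus of codimension at most one, as is automatic for $n\leq 7$. Then
\[
b_3(M)\geq r\,b_2(X)-1.
\]
In particular, if $b_3(M)\leq 1$, then $X$ is a homotopy sphere.
\end{lemma}

\begin{proof}
Consider the Leray spectral sequence $E_2^{p,q}=H^p(X;\cH^q)\Rightarrow H^{p+q}(M;\R)$ of $\pi$. The stalk of $\cH^q$ at $\pi(x)$ is $H^q(T/T_x;\R)=\bigwedge^q(\mft/\mft_x)^*$. The orbit maps $T\to T\cdot x$ embed $\cH^q$ in the constant sheaf $\bigwedge^q\mft^*$, and the quotient sheaf is supported on $\Gamma$.

As $\Gamma$ is one-dimensional, $E_2^{2,1}$ surjects onto $H^2(X;\mft^*)$, which has dimension $r\,b_2(X)$. A global section of $\cH^2$ is a constant two-form on $\mft$ whose kernel contains every $\mft_x$. Hence $E_2^{0,2}=0$. The only other differential involving $E^{2,1}$ has target $E_2^{4,0}=\R$. This proves the inequality.

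Now let $b_3(M)\leq 1$. For $r\geq 3$ we get $b_2(X)=0$. For $r=2$ the number $b_3(M)$ is even, hence zero, and again $b_2(X)=0$.
\end{proof}

Suppose now that $X$ is a homotopy sphere, and orient it. Since $\Gamma$ has codimension three, $X\setminus\Gamma$ is simply connected. By Alexander duality, $H_2(X\setminus\Gamma)\cong H^1(\Gamma)$ is generated by the two-spheres linking the edges. So the Euler class of the principal bundle $M\setminus S\to X\setminus\Gamma$ is an element
\[
\lambda\in\Hom(H^1(\Gamma),\Lambda)=H_1(\Gamma;\Lambda).
\]
The coefficient $\lambda(e)$ of an oriented edge $e$ is the value of the Euler class on its linking sphere. Over this sphere the bundle is $T\times_{C_e}S^3$, so $\lambda(e)$ generates $\pi_1(C_e)$. As $S$ has codimension four, $M\setminus S$ is simply connected. The homotopy sequence of the bundle then shows that $\lambda:H^1(\Gamma)\to\Lambda$ is onto. Thus, if $\Gamma$ is connected, $(\Gamma,\lambda)$ is admissible in the following sense.

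\begin{definition}
An \emph{admissible graph} for $T$ is a connected trivalent graph $\Gamma$ without loops, together with a cycle $\lambda\in H_1(\Gamma;\Lambda)$, such that the $\lambda(e)$ generate $\Lambda$, and those at any one vertex generate a direct summand of rank two. It is \emph{realized} by a trivalent action on $M$ if $M/T$ is a homotopy sphere and the graph of the action is $\Gamma$, with $\pi_1(C_e)=\Z\lambda(e)$ for all $e$.
\end{definition}

Note also that $M$ is spin whenever $X$ is a homotopy sphere. Indeed, the tangent bundle of $M\setminus S$ is stably the pull-back of $TX$, and $S$ has codimension four.

\section{Strategy of the proof}\label{sec:strategy}

In Section~\ref{sec:models} we realize the admissible graphs with at most six vertices by actions on the manifolds in Theorem~\ref{thm:main}. In Section~\ref{sec:curv} we show that, apart from a case which is already understood, an action as in the theorem is trivalent and satisfies $v<4\chi(X)$. By Lemma~\ref{lem:b3} we have $\chi(X)=2$, so $v\leq 6$. Hence $M$ has the same labeled graph as one of the models. Finally, we prove in Section~\ref{sec:diffeo} that the labeled graph determines the diffeomorphism type.

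\section{Torus actions on the model spaces}\label{sec:models}

In each of the following examples $b_3\leq 1$, and the isotropy groups generate the acting torus. By Lemma~\ref{lem:b3} the orbit spaces are homotopy spheres.

\subsection{Spheres and their products}\label{sub:spheres}

The action of $G$ on $S^6\subset\C^3\oplus\R$ is trivalent. Its graph $\Theta$ consists of two vertices joined by three edges.

Let the maximal torus of $\SU(4)$ act on $S^7\subset\C^4$, and that of $\SU(5)$ on $S^5\times S^3\subset\C^3\times\C^2$. A point has non-trivial isotropy if and only if at least two of its coordinates vanish. It is of type (E) if two vanish, and of type (V) if three vanish. So the graph of $S^7$ is the complete graph $K_4$. The graph of $S^5\times S^3$ is the \emph{prism}, which consists of two triangles joined by three further edges.

\subsection{The group $\SU(3)$}

The pairs $(s,t)$ of diagonal unitary matrices with $\det s=\det t$, taken modulo scalars, form a four-torus. It acts on $\SU(3)$ by $g\mapsto sgt^{-1}$. The pair $(s,t)$ fixes $g$ if and only if $s_i=t_j$ whenever $g_{ij}\neq 0$.

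Thus $g$ has non-trivial isotropy precisely if one of its entries has modulus one. The monomial matrices form six orbits, indexed by permutations. At these the slice representation is that of a maximal torus of $\PU(3)$ on its three root spaces, which is of type (V). The other points of the nine connected sets $\{|g_{ij}|=1\}$ have circle isotropy, and each of these sets joins an even permutation to an odd one. The action is therefore trivalent, with graph $K_{3,3}$.

\subsection{The product of three two-spheres}\label{sub:cube}

Let $G\subset(S^1)^3$ act on $S^2\times S^2\times S^2$ by rotating the factors. This action is trivalent with $v=8$. In polar coordinates $(\vartheta_i,\varphi_i)$ on the unit spheres, the quotient metric is given on an open dense set by
\begin{equation}\label{eq:warped}
d\vartheta_1^2+d\vartheta_2^2+d\vartheta_3^2+f^2d\varphi^2,\qquad \varphi=\sum_i\varphi_i,\quad f^{-2}=\sum_i\sin^{-2}\vartheta_i.
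\end{equation}
This example will determine the constant in our Gauss--Bonnet formula.

\subsection{Graphs with at most six vertices}

\begin{prop}\label{prop:models}
Let $(\Gamma,\lambda)$ be an admissible graph for $T$ with at most six vertices.
\begin{enumerate}
\item If $\dim T=2$, it is realized on one of the nine manifolds in Theorem~\ref{thm:main}(1).
\item If $\dim T=3$ and $\Gamma$ has no multiple edges, it is realized on $S^7$, on an Eschenburg space, or on a quotient of $S^5\times S^3$ by a free linear circle action.
\end{enumerate}
\end{prop}

\begin{proof}
First assume that there are no multiple edges. Then $\Gamma$ is $K_4$, $K_{3,3}$ or the prism. Let $Z$ be $S^7$, $\SU(3)$ or $S^5\times S^3$ accordingly, with the action of the torus $T_Z$ described above. Its Euler class $\lambda_Z:H^1(\Gamma)\to\pi_1(T_Z)$ is onto. Both groups are free of rank $v/2+1$, so $\lambda_Z$ is an isomorphism.

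The surjection $\lambda\circ\lambda_Z^{-1}$ induces an epimorphism $T_Z\to T$ with connected kernel $K$. It maps the lattice of the isotropy group at each vertex isomorphically onto a direct summand of $\Lambda$. Hence it is injective on all isotropy groups, and $K$ acts freely on $Z$. The $T$-manifold $Z/K$ is simply connected, has the same orbit space as $Z$, and realizes $(\Gamma,\lambda)$. This proves (2).

From now on let $\dim T=2$. For $K_4$ we obtain $S^7/S^1=\C P^3$. For $K_{3,3}$ we obtain the quotient of $\SU(3)$ by a free two-sided action of a two-torus. By Eschenburg's classification \cite{Es84} (see also \cite{DV}), such a quotient is diffeomorphic to $\SU(3)/T^2$ or to $\SU(3)/\!/T^2$.

Next let $\Gamma$ be the prism. Orient one of its triangles cyclically, and let $x_1,x_2,x_3\in\Lambda\cong\Z^2$ be the values of $\lambda$ on it. Up to sign, the values on the three connecting edges are the differences $x_i-x_{i+1}$. The determinant of two of these differences is, up to sign,
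\[
d=\det(x_1,x_2)+\det(x_2,x_3)+\det(x_3,x_1).
\]
Each summand is $\pm1$, so $|d|$ is $1$ or $3$. The other triangle gives the same value of $|d|$.

If $|d|=1$, collapsing either triangle to a vertex gives an admissible $K_4$. Realize both graphs on $\C P^3$, and form the equivariant connected sum at the two new vertices. This realizes $(\Gamma,\lambda)$ on $\C P^3\#\C P^3$.

If $|d|=3$, the three summands are equal, and so $x_1+x_2+x_3=0$. The same holds for the other triangle. Let $\varepsilon_1,\dots,\varepsilon_5$ be the standard basis of $\Z^5$. Along the two triangles of $S^5\times S^3$, the cycle $\lambda_Z$ takes the values $\varepsilon_i-\varepsilon_j$, $i=1,2,3$, up to a common sign, where $j=4$ or $j=5$. Hence the Lie algebra of $K$ is spanned by $(1,1,1,-3,0)$ and $(1,1,1,0,-3)$. So $K=\{(t,t,t,s,s^{-1}t^{-3})\}$, and $Z/K$ is diffeomorphic to $P(\cO\oplus\cO(3))$.

It remains to treat multiple edges. The graph $\Theta$ is realized on $S^6$. Otherwise there are vertices $p,q$ joined by exactly two edges. Let the remaining edges at these vertices run from $p'$ to $p$ and from $q$ to $q'$. As $\lambda$ is a cycle, it has the same value $\alpha$ on both. In particular $p'\neq q'$. Delete $p$ and $q$, and join $p'$ to $q'$ by an edge $e$ with value $\alpha$. The result is an admissible graph with $v-2$ vertices, which by induction is realized on a manifold $M_0$.

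Let $T$ act on $S^6$ with the three labels that occur at $p$. Choose an orbit over an interior point of $e$ in $M_0$, and an orbit of type (E) with the same isotropy group in $S^6$. These two circles have equivariantly diffeomorphic tubular neighborhoods. Remove them and glue the boundaries. The resulting $T$-manifold has orbit space $(M_0/T)\#(S^6/T)$ and realizes $(\Gamma,\lambda)$. It arises from $M_0$ by surgery on a circle, so it is the connected sum of $M_0$ with a linear $S^4$-bundle over $S^2$. Since it is spin, it is $M_0\#(S^2\times S^4)$. For $v=4$ we have $M_0=S^6$, and for $v=6$ the manifold $M_0$ is $\C P^3$ or $S^2\times S^4$. This completes the list.
\end{proof}

\section{The graphs of positively curved manifolds}\label{sec:curv}

The following reduction is essentially contained in \cite[Sections 2 and 3]{FR}. We include a proof, since we need the exact slice representations.

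\begin{lemma}\label{lem:reduction}
Let $n\in\{6,7\}$, and let $M$ have an invariant metric of positive sectional curvature. Suppose that no element of $T$ has a fixed point component of codimension two. Then the action is trivalent. If $n=7$, the preimage of each closed edge has finite fundamental group, and $\Gamma$ has no multiple edges.
\end{lemma}

\begin{proof}
We use the theorem of Berger and Sugahara (see \cite{GS}): an isometric torus action on a closed positively curved manifold has a fixed point in even dimensions, and an orbit of dimension at most one in odd dimensions. In particular there are points $x\in M$ with $\dim T_x\geq 2$.

Let $x$ be such a point. We cannot have $\dim T_x=3$, since a maximal torus of $\SO(7)$ contains elements with fixed space of codimension two. So $T_x$ is the product of a two-torus and a finite cyclic group, and is topologically generated by one element. It acts faithfully on the six-dimensional slice and preserves its orientation. Hence it lies in a maximal torus of $\SO(6)$, where it is the kernel of a character $z_1^{a_1}z_2^{a_2}z_3^{a_3}$. By our assumption it meets the three coordinate circles trivially. This means that $a_i=\pm1$ for all $i$, so $x$ is of type (V).

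Now let $y$ be a point with $T_y\neq 1$ and $\dim T_y\leq 1$. Choose $1\neq g\in T_y$, and let $F$ be the fixed point component of $g$ through $y$. It is invariant, totally geodesic and of even codimension. It therefore contains an orbit of type (V), and near this orbit it corresponds to a coordinate axis in $\C^3$. So $F$ has codimension four and is fixed by a circle $C$, which acts on the normal spaces by complex scalar multiplication. In particular $F$ is orientable.

The orbit of $y$ has codimension one in $F$, and $T_y$ preserves the orientation of $F$. Hence $T_y$ acts trivially on $T_yF$, and it acts faithfully and complex linearly on the normal space $\C^2$. Any element of $T_y$ can be multiplied by an element of $C$ so that it has eigenvalue $1$ on $\C^2$. By our assumption the product is the identity. Thus $T_y=C$, and $y$ is of type (E). This shows that the action is trivalent.

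For $n=7$ the preimage of a closed edge is a totally geodesic three-manifold, so its fundamental group is finite. If two vertices were joined by two edges, they would have the same isotropy group. The preimage of either edge would then consist of two solid tori glued along their meridians, that is, it would be $S^1\times S^2$.
\end{proof}

We come to the main step. An invariant metric on $M$ induces a Riemannian metric on $X\setminus\Gamma$. Let $\Eu$ be its Euler form, normalized as in the Chern--Gauss--Bonnet theorem. Let $X_\delta$ be the complement in $X\setminus\Gamma$ of the open $\delta$-balls around the vertices.

\begin{theorem}\label{thm:GB}
For a trivalent action and any invariant metric, $\Eu$ is integrable over $X_\delta$ for small $\delta>0$, and
\[
\lim_{\delta\to0}\int_{X_\delta}\Eu=\chi(X)-\frac v4.
\]
\end{theorem}

\begin{proof}
The curvature of $X\setminus\Gamma$ is unbounded near $\Gamma$. We shall see that its Levi-Civita connection nevertheless extends smoothly to a compactification of $X_\delta$.

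Let $M_\delta$ be the complement in $M$ of the open $\delta$-tubes around the orbits of type (V). The set $S\cap M_\delta$ is a totally geodesic submanifold of codimension four which meets $\partial M_\delta$ orthogonally. Let $b:\hat M_\delta\to M_\delta$ be the oriented blow-up along it. Thus each point of $S\cap M_\delta$ is replaced by its sphere of unit normal vectors $u$, and in a collar $b(u,\rho)=\exp(\rho u)$, $\rho\geq0$.

The torus acts freely on $\hat M_\delta$. The quotient $Y$ is a compact manifold with corners which contains $X_\delta$ as an open dense subset. It has an \emph{edge face} $I\times S^2$ for every edge, and a \emph{vertex face}, a three-sphere with three holes, for every vertex. It is the complement of a regular neighborhood of $\Gamma$ in $X$, so
\begin{equation}\label{eq:chiY}
\chi(Y)=\chi(X)-\chi(\Gamma)=\chi(X)+\frac v2.
\end{equation}

For $a\in\mft$ let $K_a$ be the associated Killing field. Over $M\setminus S$ let $H$ be the horizontal bundle, $P$ the orthogonal projection onto it, and $\theta$ the $\mft$-valued connection form with kernel $H$. The pull-back to $H$ of the Levi-Civita connection of $X\setminus\Gamma$ is
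\begin{equation}\label{eq:D}
D_w\sigma=P\big(\nabla_w\sigma-\nabla_\sigma K_a\big),\qquad\text{where }a=\theta(w).
\end{equation}
Indeed, let $\sigma$ be an invariant section of $H$. For horizontal $w$ this is O'Neill's formula, and for $w=K_a$ both sides vanish because $[K_a,\sigma]=0$.

\begin{sublemma}\label{sub:extend}
The bundle $H$ extends to a smooth subbundle of $b^*TM$, and $\theta$ and $D$ extend smoothly to $\hat M_\delta$. For a smooth family of invariant metrics, with the blow-up kept fixed, these extensions depend smoothly on the parameter.
\end{sublemma}

\begin{proof}[Proof of Sublemma \ref{sub:extend}]
We work near an edge $e$. Choose a basis $a_0,\dots,a_{r-1}$ of $\mft$ such that $a_0$ generates $C_e$ with period $2\pi$, and put $K_i=K_{a_i}$. Along $S$ the endomorphism $J=\nabla K_0$ vanishes on $TS$ and is a complex structure on the normal bundle. We have $K_0\circ b=\rho\hat K$ for a smooth section $\hat K$ of $b^*TM$ with $\hat K(u,0)=Ju$. The sections $\hat K,K_1,\dots,K_{r-1}$ are linearly independent up to the boundary. So their orthogonal complement $H$ and the projection $P$ extend smoothly.

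For a tangent vector $w$ of $\hat M_\delta$, write the vertical part of $db(w)$ as
\[
c_0(w)\hat K+\sum_{i\geq1}c_i(w)K_i.
\]
The $c_i$ are smooth one-forms, and $\theta=\rho^{-1}c_0\,a_0+\sum_{i\geq1}c_i\,a_i$. At a point $(u,0)$ the image of $db$ is $TS\oplus\R u$, and the $K_i$ with $i\geq 1$ lie in $TS$. For every invariant metric, $Ju$ is orthogonal to $TS\oplus\R u$. Hence $c_0$ vanishes at all points with $\rho=0$. So $\theta$ is smooth, and by \eqref{eq:D} so is $D$. The same argument applies with parameters.
\end{proof}

By continuity, $D$ is still invariant, and invariant sections are still parallel along the orbits. Therefore $(H,D)$ descends to a Euclidean bundle with a metric connection on $Y$, which we denote by the same letters. Over $X_\delta$ it is the tangent bundle with its Levi-Civita connection. In particular $\Eu$ extends smoothly to $Y$.

Next we describe $D$ on an edge face. Let $\gamma:[0,\ell]\to S\cap M_\delta$ be a horizontal lift of the edge, parametrized by arc length. It is a geodesic. Along $S$ the tensor $J$ is parallel, because $\nabla_wJ=R(w,K_0)=0$. So parallel transport identifies the normal spaces of $S$ along $\gamma$ with $\C^2$. The unit normal vectors along $\gamma$ form a submanifold $[0,\ell]\times S^3\subset\hat M_\delta$, and its quotient by $C_e$ is the edge face. Over it, $H$ is the orthogonal complement of $Ju$ in the trivial bundle $\R\gamma'\oplus\C^2$.

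\begin{sublemma}\label{sub:edge}
Let $w=(c\,\partial_s,w_0)$ be tangent to $[0,\ell]\times S^3$ at $(s,u)$. In the above trivialization,
\[
D_w\sigma=P\big(\partial_w\sigma-\langle w_0,Ju\rangle J\sigma\big).
\]
In particular, $(H,D)$ is pulled back from $S^3$ and does not depend on $M$ or on the metric.
\end{sublemma}

\begin{proof}[Proof of Sublemma \ref{sub:edge}]
Extend $w$ to the collar, independently of $\rho$. Along the geodesic $\rho\mapsto\exp(\rho u)$ the vector fields $db(w)$ and $K_i$ are Jacobi fields. In a parallel frame we therefore have
\[
db(w)=c\gamma'+\rho w_0+O(\rho^2),\qquad \hat K=Ju+O(\rho^2),
\]
and $K_i=K_i(\gamma(s))+\rho\nabla_uK_i+O(\rho^2)$ for $i\geq1$. Here $K_i(\gamma(s))$ is tangent to $S$ and orthogonal to $\gamma'$. The vector $\nabla_uK_i$ is normal to $S$, because $\nabla K_i$ is skew-symmetric and preserves $TS$. Hence
\[
\langle db(w),\hat K\rangle=\rho\langle w_0,Ju\rangle+O(\rho^2),\qquad \langle db(w),K_i\rangle=O(\rho^2),\qquad \langle\hat K,K_i\rangle=O(\rho).
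\]
It follows that $\theta(w)=\langle w_0,Ju\rangle a_0$ at $\rho=0$. Now apply \eqref{eq:D}.
\end{proof}

Define a unit section $\nu$ of $H$ along $\partial Y$ as follows. On a vertex face let $\nu$ be the gradient of the distance from the vertex. On an edge face let
\[
\nu(s,u)=\cos(\pi s/\ell)\,\gamma'(s)+\sin(\pi s/\ell)\,u.
\]
The two definitions agree at the corners. Chern's transgression formula \cite{Ch45} gives
\begin{equation}\label{eq:chern}
\int_Y\Eu=e(H,\nu)+\int_{\partial Y}\Phi(D,\nu).
\end{equation}
Here $e(H,\nu)$ is the algebraic number of zeros of a generic extension of $\nu$ to $Y$. The three-form $\Phi(D,\nu)$ is a universal expression in $\nu$, $D\nu$ and the curvature of $D$. The orientation of $H$ is induced by that of $Y$, so none of the three terms depends on its choice.

We claim that $e(H,\nu)=\chi(Y)$. To see this, push the edge faces into $Y$, to $\rho=\epsilon$, where $H$ is the tangent bundle. As $\epsilon\to0$, the inward normal of these faces converges to $u$. The inward normal of the vertex faces is $\nu$ itself. Interpolating between the two near the corners gives an inward pointing vector field whose inner product with $\nu$ is positive everywhere. So $\nu$ is homotopic to this field, and the claim follows from the Poincar\'e--Hopf theorem in even dimensions.

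By Sublemma~\ref{sub:edge}, after rescaling $[0,\ell]$ to $[0,1]$, the triple $(H,D,\nu)$ is the same on all edge faces of all trivalent actions. Hence each edge face contributes the same universal constant $c_E$ to \eqref{eq:chern}.

Now consider the face of a vertex $p$. Its contribution depends only on the metric of $X\setminus\Gamma$ near $p$, and does not change if this metric is scaled. Write $T=T'\times T_p$ and divide a neighborhood of the orbit by the free action of $T'$. We obtain a Riemannian six-manifold with an isometric action of $T_p\cong G$ and the same orbit space. In normal coordinates at the fixed point, its metric $g$ is a $G$-invariant metric near $0\in\C^3$.

Put $g_\delta(z)=g(\delta z)$. For small $\delta\geq0$ this is a smooth family of invariant metrics on the ball of radius two, and $g_0$ is the Euclidean metric. The contribution of the face is the integral of $\Phi$ over the regular part of $S^5/G$, computed with respect to $g_\delta$ and $\nu(z)=z$. By Sublemma~\ref{sub:extend}, the integrand extends smoothly to the blow-up of $S^5/G$ along its three singular points, and it depends smoothly on $\delta\geq0$. As $\delta\to0$, the contribution therefore tends to a universal constant $c_V$.

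Together with \eqref{eq:chiY} and \eqref{eq:chern} this gives
\[
\lim_{\delta\to0}\int_{X_\delta}\Eu=\chi(X)+\frac v2+\frac{3v}{2}c_E+v\,c_V=\chi(X)-\kappa v
\]
with a universal constant $\kappa$. We determine it from the example in Section~\ref{sub:cube}. The metric \eqref{eq:warped} is a warped product over a flat three-dimensional base. In an adapted orthonormal frame its curvature forms $\Omega_{12},\Omega_{13},\Omega_{23}$ vanish. Every term of the Pfaffian contains one of them, so $\Eu=0$. Since $\chi(X)=2$ and $v=8$ in this example, $\kappa=1/4$.
\end{proof}

\begin{cor}\label{cor:count}
If a trivalent action preserves a metric of positive sectional curvature, then $v<4\chi(X)$.
\end{cor}

\begin{proof}
By O'Neill's formula $X\setminus\Gamma$ is positively curved. Milnor's lemma \cite{Ch55} says that at each point of a Riemannian four-manifold there is an orthonormal frame in which
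\[
\Eu=\frac{1}{4\pi^2}\big(K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}+R_{1234}^2+R_{1342}^2+R_{1423}^2\big)\vol,
\]
where the $K_{ij}$ are sectional curvatures. So $\Eu$ is a positive form. As $X_\delta$ increases when $\delta$ decreases, the limit in Theorem~\ref{thm:GB} is positive.
\end{proof}

\begin{remark}
In non-negative curvature the same proof gives $v\leq4\chi(X)$, with equality for $S^2\times S^2\times S^2$. In particular, a non-negatively curved trivalent six-manifold with $b_3=0$ has at most eight fixed points.
\end{remark}

\section{Diffeomorphism types}\label{sec:diffeo}

In dimension six, results of the following kind are due to Goertsches, Konstantis and Zoller \cite{GKZ1,GKZ2}. See also \cite{Ay} for the topological classification of complexity one actions. We give a proof which works in all dimensions.

\begin{prop}\label{prop:rigid}
Let $M$ and $M'$ carry trivalent $T$-actions whose orbit spaces $X$ and $X'$ are homotopy spheres. Suppose that their graphs are connected, and isomorphic as graphs labeled by circle subgroups of $T$. Then $M$ and $M'$ are diffeomorphic. They are also equivariantly homeomorphic.
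\end{prop}

\begin{proof}
We identify the two graphs and use the auxiliary metrics of Section~\ref{sec:trivalent}.

We first construct an equivariant diffeomorphism $\psi$ between neighborhoods of $S$ and $S'$. The labels at a vertex generate its isotropy group, and they are the kernels of the weights of the slice representation. So we can define $\psi$ near each orbit of type (V) by a linear isometry of slices which respects the edges. Over an open edge $e$ the normal bundle of $S$ is $(0,1)\times(T\times_{C_e}\C^2)$, and likewise for $S'$. The group $(T\times\U(2))/C_e$ of equivariant isometric automorphisms of the bundle $T\times_{C_e}\C^2$ is connected. Hence the identifications at the two ends extend to an equivariant bundle isometry over $e$. We define $\psi$ near $e$ by means of the normal exponential maps.

If we use corresponding charts at the vertices, then $\psi$ induces a diffeomorphism $\bar\psi$ between neighborhoods of $\Gamma$ in $X$ and in $X'$. Orient $X$ and $X'$ so that $\bar\psi$ preserves the orientation. The Euler classes $\lambda$ and $\lambda'$ then agree.

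In a simply connected four-manifold, any two systems of disjoint arcs with the same end germs are isotopic, by general position. So $\Gamma$ lies in the interior of smooth balls $B\subset X$ and $B'\subset X'$. Moreover, by the disc theorem and the same fact, there is a diffeomorphism $\phi:B\to B'$ which agrees with $\bar\psi$ near the vertices and on the edges. Along each edge, the normal derivatives of $\phi$ and $\bar\psi$ differ by a loop in $\mathrm{GL}^+(3,\R)\simeq\SO(3)$. The action of $\U(2)$ on $\C^2/S^1=\R^3$ induces a surjection $\pi_1(\U(2))\to\pi_1(\SO(3))$. So we can change the bundle isometry defining $\psi$ by a loop in $\U(2)$ to make this loop null-homotopic. By uniqueness of tubular neighborhoods we may then assume that $\phi=\bar\psi$ on a regular neighborhood $N$ of $\Gamma$.

The space $B\setminus\Gamma$ is simply connected, and its second homology is generated by the linking spheres. Since $\lambda=\lambda'$, the map $\phi$ lifts to an isomorphism $\Psi$ of the principal bundles over $B\setminus\Gamma$ and $B'\setminus\Gamma$. Over $N\setminus\Gamma$ we have $\Psi=(f\circ\pi)\cdot\psi$ for a smooth map $f:N\setminus\Gamma\to T$.

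Since $\Gamma$ has codimension three, $H^1(N;\Lambda)\cong H^1(N\setminus\Gamma;\Lambda)$. Hence we can write $f=f_0\cdot\exp(h)$ with maps $f_0:N\to T$ and $h:N\setminus\Gamma\to\mft$. By invariant smooth approximation we may assume that $f_0\circ\pi$ is smooth. Cutting off $h$ near $\Gamma$, we obtain an equivariant diffeomorphism between the preimages of $B$ and $B'$ which covers $\phi$.

The closures $\Delta$ and $\Delta'$ of $X\setminus B$ and $X'\setminus B'$ are contractible, so their preimages are $T\times\Delta$ and $T\times\Delta'$. As $\pi_3(T)=0$, we can choose the trivializations so that our map is $\mathrm{id}\times\phi$ on $T\times\partial\Delta$. By Freedman's theorem \cite{Fr}, $\phi|_{\partial\Delta}$ extends to a homeomorphism $\Delta\to\Delta'$. This gives an equivariant homeomorphism $M\to M'$.

Finally, the homotopy four-sphere $\Delta\cup_\phi\Delta'$ bounds a smooth contractible manifold $W$ \cite{KM}. We regard $W$ as an h-cobordism from $\Delta$ to $\Delta'$ relative to the boundary. Then $T\times W$ is a relative h-cobordism of dimension $n+1\geq7$. It is a product by the s-cobordism theorem, because the Whitehead group of $\Z^r$ vanishes \cite{BHS}. So $\mathrm{id}\times\phi$ extends to a diffeomorphism $T\times\Delta\to T\times\Delta'$, and $M$ is diffeomorphic to $M'$.
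\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that some element of $T$ has a fixed point component of codimension two. Then $M$ is homeomorphic to a sphere or a complex projective space, by \cite[Lemma 2.1]{FR}. In dimension six it is then diffeomorphic to $S^6$ or $\C P^3$, by Wall's classification \cite{Wa}.

Otherwise the action is trivalent, by Lemma~\ref{lem:reduction}. By Lemma~\ref{lem:b3}, $X$ is a homotopy sphere. So Corollary~\ref{cor:count} gives $v<8$, and $v\leq6$ because $v$ is even.

The graph $\Gamma$ is connected. For $n=6$ we have $b_3(M)=0$, and connectedness was noted in Section~\ref{sec:trivalent}. For $n=7$ there are no multiple edges, so each component of $\Gamma$ has at least four vertices, and there can be only one. Thus $(\Gamma,\lambda)$ is admissible. By Propositions~\ref{prop:models} and~\ref{prop:rigid}, $M$ is diffeomorphic and equivariantly homeomorphic to one of the models.

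It remains to compute the cohomology of $M=Z/K$, where $Z$ is $\SU(3)$ or $S^5\times S^3$ and $K$ is a circle. Consider the spectral sequence of $Z\to M\to BK$. Let $y_3,y_5$ be the generators of $H^*(Z;\Z)$, and let $x$ generate $H^2(BK;\Z)$. Then $y_3$ transgresses to $mx^2$ for some $m\in\Z$. If $m\neq0$, then $M$ has the real cohomology ring of $S^2\times S^5$.

For $Z=\SU(3)$ the number $m$ is odd. Otherwise $y_3$ and $y_5=\mathrm{Sq}^2y_3$ would both survive modulo two, which is impossible as $M$ is finite-dimensional. For $Z=S^5\times S^3$ the number $m$ is, up to sign, the product of the two weights of $K$ on $\C^2$. If one of them were zero, the preimage of an edge would be $(S^3\times S^1)/K=(S^3/K)\times S^1$. This contradicts Lemma~\ref{lem:reduction}.
\end{proof}

\begin{remark}
Without any assumption on $b_3$, Lemma~\ref{lem:b3} and Corollary~\ref{cor:count} show that a closed simply connected positively curved six-manifold with an effective isometric $T^2$-action satisfies $\chi(M)\leq 6+2b_3(M)$.
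\end{remark}

\begin{remark}
The graphs $\Theta$, $K_4$ and $K_{3,3}$ give the spheres, $\C P^3$, the two flag manifolds and the Eschenburg spaces. Each of the other models in Proposition~\ref{prop:models} has a graph which contains two disjoint cycles. To exclude these models it would therefore suffice to show that in positive curvature any two cycles of $\Gamma$ meet. Theorem~\ref{thm:GB} cannot detect this, since it only involves the number of vertices.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} M.~Amann and L.~Kennard, \emph{Positive curvature and torus symmetry in small dimensions, I: Dimensions 10, 12, 14, and 16}, arXiv:1512.01302.

\bibitem{Ay} A.~Ayzenberg, \emph{Torus actions of complexity one and their local properties}, Proc. Steklov Inst. Math. \textbf{302} (2018), 16--32.

\bibitem{AM} A.~Ayzenberg and M.~Masuda, \emph{Orbit spaces of equivariantly formal torus actions of complexity one}, arXiv:1912.11696.

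\bibitem{BHS} H.~Bass, A.~Heller and R.~G. Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{22} (1964), 61--79.

\bibitem{Ch45} S.-S. Chern, \emph{On the curvatura integra in a Riemannian manifold}, Ann. of Math. \textbf{46} (1945), 674--684.

\bibitem{Ch55} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg \textbf{20} (1955), 117--126.

\bibitem{DV} J.~DeVito, \emph{The classification of compact simply connected biquotients in dimension 6 and 7}, Math. Ann. \textbf{368} (2017), 1493--1541.

\bibitem{Es82} J.-H. Eschenburg, \emph{New examples of manifolds with strictly positive curvature}, Invent. Math. \textbf{66} (1982), 469--480.

\bibitem{Es84} J.-H. Eschenburg, \emph{Freie isometrische Aktionen auf kompakten Lie-Gruppen mit positiv gekr\"ummten Orbitr\"aumen}, Schriftenreihe Math. Inst. Univ. M\"unster (2) \textbf{32}, 1984.

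\bibitem{FR} F.~Fang and X.~Rong, \emph{Homeomorphism classification of positively curved manifolds with almost maximal symmetry rank}, Math. Ann. \textbf{332} (2005), 81--101. Numbering as in arXiv:math/0311183.

\bibitem{Fr} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{GKZ1} O.~Goertsches, P.~Konstantis and L.~Zoller, \emph{GKM theory and Hamiltonian non-K\"ahler actions in dimension 6}, arXiv:1903.11684.

\bibitem{GKZ2} O.~Goertsches, P.~Konstantis and L.~Zoller, \emph{The GKM correspondence in dimension 6}, arXiv:2210.01856.

\bibitem{GW} O.~Goertsches and M.~Wiemeler, \emph{Positively curved GKM-manifolds}, Int. Math. Res. Not. IMRN (2015), no.~22, 12015--12041.

\bibitem{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent. Math. \textbf{131} (1998), 25--83.

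\bibitem{GS} K.~Grove and C.~Searle, \emph{Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra \textbf{91} (1994), 137--142.

\bibitem{Ha} S.~Halperin, \emph{Finiteness in the minimal models of Sullivan}, Trans. Amer. Math. Soc. \textbf{230} (1977), 173--199.

\bibitem{He} M.~Herrmann, \emph{Classification and characterization of rationally elliptic manifolds in low dimensions}, Math. Z. \textbf{288} (2018).

\bibitem{HK} W.-Y. Hsiang and B.~Kleiner, \emph{On the topology of positively curved 4-manifolds with symmetry}, J. Differential Geom. \textbf{29} (1989), 615--621.

\bibitem{KWW} L.~Kennard, M.~Wiemeler and B.~Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem{KM} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem{Ni} J.~Nienhaus, \emph{An improved four-periodicity theorem and a conjecture of Hopf with symmetry}, arXiv:2211.13151.

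\bibitem{NW} J.~Nienhaus and D.~Wulle, \emph{The Hopf conjecture with $T^3$-symmetry}, arXiv:2610.22173.

\bibitem{Ro} X.~Rong, \emph{Positively curved manifolds with almost maximal symmetry rank}, Geom. Dedicata \textbf{95} (2002), 157--182.

\bibitem{Wa} C.~T.~C. Wall, \emph{Classification problems in differential topology. V. On certain 6-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

\bibitem{Wi} B.~Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. \textbf{191} (2003), 259--297.

\end{thebibliography}

\end{document}
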